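\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\al}{\alpha}
\newcommand{\del}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\kap}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\vp}{\varphi}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\lr}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
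\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dv}{div}

\title[The absolute period foliation of an algebraic family]{Ergodicity of the absolute period foliation of an algebraic family of holomorphic 1-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be an irreducible algebraic subvariety of the Hodge bundle over $\cA_g$, $g\geq 2$, that is Hodge generic and invariant under scaling. We show that the absolute period foliation of the area-$1$ locus of $Z$ is ergodic if and only if $\dim Z\geq 2g+1$, that is, as soon as its leaves have positive dimension. No $\GL^+(2,\R)$-action is assumed. The result applies to all stratum components with at least two zeros, to their Hodge generic subvarieties of small codimension, and to the Hodge bundle over any Hodge generic family of curves or abelian varieties with more than $g$ moduli. The proof combines Hodge theory with an inequality on the Heisenberg group.
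\end{abstract}

\maketitle

\section{Introduction}

Let $\cA_g$ be the moduli space of principally polarized abelian varieties of dimension $g\geq2$, and let $\Om\cA_g\to\cA_g$ be the bundle of nonzero holomorphic $1$-forms. Passing to Jacobians maps the space $\Om\cM_g$ of holomorphic $1$-forms on Riemann surfaces, and each of its strata, to $\Om\cA_g$ with finite fibers. Any subvariety of $\Om\cA_g$ carries an absolute period foliation, along whose leaves the cohomology class of the form is constant.

This foliation is known to be ergodic on $\Om\cM_g$ \cite{CDF,Ham,McM} and on stratum components with at least two zeros \cite{CW,Win}. In general genus, the known proofs use the special structure of these spaces: surgeries, degenerations, or the action of $\GL^+(2,\R)$. In this paper, we show that ergodicity is a general property of algebraic families. For a Hodge generic family it follows from a dimension count. \\

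\paragraph{\bf Absolute periods.} Let $Z\subset\Om\cA_g$ be an irreducible subvariety that is invariant under scaling by $\C^\ast$. Sending a form to its cohomology class defines a local period map $\Phi:Z\to\C^{2g}$. On the Zariski open set of smooth points where $d\Phi$ has maximal rank, the fibers of $\Phi$ form the \emph{absolute period foliation} of $Z$. Its leaves have dimension at least $\dim Z-2g$.

The area of a form depends only on its cohomology class, so the area-$1$ locus $Z_1$ is a union of leaves. The foliation of $Z_1$ is \emph{ergodic} if every measurable union of leaves is null or conull for the Lebesgue measure class. In that case almost every leaf is dense in $Z_1$.

A subvariety of $\cA_g$ or $\Om\cA_g$ is \emph{Hodge generic} if one of its points has Mumford--Tate group $\GSp_{2g}$. This holds whenever its monodromy group is Zariski dense in $\Sp(2g,\R)$. \\

\paragraph{\bf Main results.} Our main theorem is the following.

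\begin{thm}\label{thm:main}
Let $Z\subset\Om\cA_g$ be an irreducible Hodge generic subvariety that is invariant under scaling, with $g\geq2$. The absolute period foliation of $Z_1$ is ergodic if and only if $\dim Z\geq 2g+1$. If $\dim Z\leq 2g$, its leaves are points.
\end{thm}

Two special cases are worth stating separately.

\begin{cor}\label{cor:bundle}
Let $S$ be an irreducible Hodge generic subvariety of $\cM_g$ or $\cA_g$. The absolute period foliation of the space of area-$1$ forms over $S$ is ergodic if and only if $\dim S\geq g+1$.
\end{cor}

For example, the foliation is ergodic over each gonality locus in $\cM_g$, over the locus of smooth plane curves of any degree at least $4$, and over the locus of intermediate Jacobians of cubic threefolds. These loci are Hodge generic by \cite{AC,Bea}. Trigonal curves and plane curves of large genus lie in loci of large codimension, and the definitions of these loci make no reference to the flat geometry of a form.

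\begin{cor}\label{cor:strata}
Let $\cC$ be a component of a stratum in $\Om\cM_g$ with $n\geq2$ zeros. Let $Z\subset\cC$ be an irreducible Hodge generic subvariety of codimension at most $n-2$ that is invariant under scaling. Then the absolute period foliation of $Z_1$ is ergodic. In particular, this holds for $Z=\cC$.
\end{cor}

The case $Z=\cC$ is due to Winsor \cite{Win} for most components and to Chaika--Weiss \cite{CW} in general. Our proof treats all components together and does not use measure rigidity. \\

\paragraph{\bf Summands of cohomology.} We will prove a more flexible statement. A \emph{family of holomorphic $1$-forms} consists of the following data.
\begin{itemize}
\item A smooth irreducible quasi-projective variety $B$, with a polarized abelian scheme over it.
\item A real variation of Hodge structure $\V$ of rank $2g\geq4$ that is a direct summand of the first cohomology of this abelian scheme.
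\item An algebraic line subbundle $L\subset\V^{1,0}$.
\end{itemize}
The complement $Z$ of the zero section in $L$ has a period map, an absolute period foliation, and an area-$1$ locus $Z_1$ as before.

\begin{thm}\label{thm:family}
Suppose that the monodromy group of $\V$ is Zariski dense in $\Sp(2g,\R)$, and that the Hodge structure of $\V$ is nonconstant along some leaf. Then the absolute period foliation of $Z_1$ is ergodic.
\end{thm}

The hypothesis on monodromy cannot simply be dropped. On a product of two families, the ratio of the areas of the two components of a form is constant along leaves.

\begin{cor}\label{cor:orbit}
Let $\cM$ be a $\GL^+(2,\R)$-orbit closure of rank at least $2$ with field of definition $\Q$. Either the absolute period foliation of $\cM_1$ is ergodic, or all of its leaves are closed algebraic subvarieties of $\cM$.
\end{cor}

\paragraph{\bf Open questions.} Our results concern almost every leaf. We do not classify leaf closures, exhibit explicit dense leaves, or prove that spaces of isoperiodic forms are connected, as is done for many strata in \cite{CDF,Win,Win2}. Theorem \ref{thm:main} suggests that such statements may hold far more widely.

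\begin{ques}
Let $Z$ be as in Theorem \ref{thm:main}, with $\dim Z\geq2g+1$ and $g\geq3$. Outside a proper subvariety of $Z$, is every leaf whose periods are dense in $\C$ dense in its fixed-area locus?
\end{ques}

\begin{ques}
For such $Z$, is the typical fiber of the period map on the monodromy cover of $Z$ connected?
\end{ques}

\paragraph{\bf Methods.} Let $f$ be the indicator function of a measurable union of leaves. If $f$ were smooth, its differential would be a flat section of a Hodge bundle along each leaf. The Hodge norm of such a section is subharmonic. Integrating its Laplacian over $Z_1$ would show that $df$ vanishes in every direction in which the Hodge structure moves. Our task is to run this argument for a function with no regularity, on a foliation with arbitrary algebraic singularities.

In Section \ref{sec:period}, we use an Ax--Schanuel theorem to show that the Hodge structure moves in all directions orthogonal to the form. Displacing the real part of the form in these directions generates a Heisenberg group. In Section \ref{sec:heis}, we replace $|df|^2$ by a bounded quantity, built from the resolvent of a Laplacian on this group at a small scale $\del$. The main observation is that this quantity is still subharmonic in the Hodge structure.

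Integrating its Laplacian now produces errors. They come from points where the period map cannot be inverted on a ball of radius $\del$, and from the transverse variation of the Hodge structure. The charts built in Section \ref{sec:charts} let us show in Section \ref{sec:erg} that both errors are $o(\del)$ along a sequence of scales. This is exactly what is needed. If an indicator function changes on a set of measure $o(\del)$ under a displacement of size $\del$, then its derivative in that direction is zero. \\

\paragraph{\bf Notes and references.} McMullen \cite{McM} proved ergodicity on $\Om\cA_g$ using homogeneous dynamics, and deduced it for $\Om\cM_2$ and $\Om\cM_3$. All genera were handled by Calsamiglia--Deroin--Francaviglia \cite{CDF}, who also classified leaf closures, and by Hamenst\"adt \cite{Ham}. Winsor \cite{Win} proved ergodicity for connected strata and one further series of components, by showing that typical spaces of isoperiodic forms are connected. He later described leaf closures in these components outside a proper subvariety \cite{Win2}. Chaika--Weiss \cite{CW} proved that real Rel flows are ergodic, using the measure rigidity theorem of \cite{BEFR}. Ygouf \cite{Ygo} treated orbit closures of rank $1$. As far as we know, ergodicity was not previously known for any general class of subvarieties without a $\GL^+(2,\R)$-action.

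Several of our tools come from other settings. Subharmonicity of Hodge norms is classical \cite{Sch}, and Forni \cite{For} used it to produce hyperbolicity in Teichm\"uller dynamics. Ax--Schanuel theorems were applied to the rank of Betti maps in \cite{ACZ}. For random diffeomorphisms of compact manifolds, expansion of covectors is used to control invariant functions in \cite{DD,DDZ}. Those results assume uniform expansion, which is not available here. Lemma \ref{lem:loc} is a form of the sharp G\aa rding inequality \cite[\S18.1]{Hor}, and our last step is in the spirit of \cite{Bre}.

\section{Period maps of algebraic families}\label{sec:period}

We set notation and show that the hypotheses of Theorem \ref{thm:family} force the period map to be nondegenerate in two senses. \\

\paragraph{\bf Hodge structures.} Let $(B,\V,L)$ be a family, and let $V$ be a fiber of $\V$, with symplectic form $\lr{\cdot,\cdot}$. A Hodge structure on $V$ is given by a complex structure $J$. The class $\om=a+ib$ has type $(1,0)$ when $b=Ja$. The Hodge norm is $|v|^2=\lr{v,Jv}$, and $\Area(\om)=\lr{a,b}$. We write
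\[
E_\om=\{a,b\}^\perp\subset V .
\]
Along a leaf, $E_\om$ is a fixed symplectic vector space of dimension $2g-2$, and its Hodge structure varies holomorphically.

By \emph{shrinking} $B$, we mean passing to a connected finite \'etale cover of a Zariski open subset. This preserves the hypotheses of Theorem \ref{thm:family}, and it is enough to prove the theorem after shrinking. \\

\paragraph{\bf Ax--Schanuel.} We will use the following theorem.

\begin{thm}\label{thm:AS} (\cite{BCFN}, Theorem A)
Let $G$ be a complex semisimple group, and let $P\to W$ be a principal $G$-bundle with an algebraic flat connection whose Galois group is $G$. Let $Q\subset P$ be an irreducible algebraic subvariety, and let $U\subset Q$ be an irreducible analytic subvariety contained in a horizontal leaf. If $\dim Q<\dim U+\dim G$, then $U$ projects into an irreducible subvariety of $W$ over which the Galois group is a proper subgroup of $G$.
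\end{thm}

For Gauss--Manin connections, the Galois group is the Zariski closure of the monodromy group. We also use Andr\'e's theorem \cite{And}: for a polarized integral variation, the identity component of this closure is a normal subgroup of the Mumford--Tate group at a very general point.

\begin{lem}\label{lem:rank}
Let $\V$ be as above, over a smooth irreducible variety $W$, with Zariski dense monodromy. Let $\sigma$ be an algebraic section of the de Rham bundle of $\V^{\oplus m}$, and let $\Psi:W\to V_\C^m$ be its local period map. Suppose the Hodge structure is nonconstant along the general fiber of $\Psi$. Then at a very general point $x$,
\[
\rank d\Psi\geq\dim\big(G\cdot\Psi(x)\big),\qquad G=\Sp(V_\C).
\]
\end{lem}

\begin{proof}
Let $v=\Psi(x)$, and let $U$ be the germ of the fiber of $\Psi$ through $x$. Let $P$ be the bundle of symplectic isomorphisms $e:V_\C\to\V_{\C,y}$. The subvariety $Q=\{(y,e):e(v)=\sigma(y)\}$ has dimension at most $\dim W+\dim G-\dim(G\cdot v)$. Parallel transport lifts $U$ to a horizontal submanifold of $Q$.

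If the lemma fails, then $\dim Q<\dim U+\dim G$. By Theorem \ref{thm:AS}, $U$ lies in an irreducible subvariety $W'$ over which the monodromy of $\V$ is not Zariski dense. Since $W'$ contains $x$, the abelian scheme has the same generic Mumford--Tate group over $W'$ and over $W$. This group contains the connected algebraic monodromy group of $W$ and normalizes that of $W'$. Hence the connected algebraic monodromy group of $\V$ over $W'$ is a proper normal subgroup of $G$, so it is trivial. By the theorem of the fixed part \cite{Sch}, the Hodge structure of $\V$ is locally constant on $W'$, and therefore on $U$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:nondeg}
Under the hypotheses of Theorem \ref{thm:family}, the following hold after shrinking $B$.
\begin{enumerate}
\item The period map $\Phi:Z\to V_\C$ is a submersion.
\item Let $U$ be a connected open subset of the leaf through $\om$. If $e\in E_\om$ and $Je$ is constant on $U$, then $e=0$.
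\end{enumerate}
\end{lem}

\begin{proof}
The Gauss--Manin connection $\nabla$ is algebraic, so nonconstancy of the Hodge structure along leaves holds on a Zariski open set. Since $G$ is transitive on $V_\C\setminus\{0\}$, Lemma \ref{lem:rank} with $W=Z$ gives (1).

For (2), let $F_0=\V^{1,0}$. Let $F_{j+1}\subset F_j$ be the kernel of the second fundamental form of $F_j$ along leaves. Its sections are the sections $\eta$ of $F_j$ such that $\nabla_\xi\eta\in F_j$ for all $\xi$ tangent to leaves. After shrinking, the $F_j$ are algebraic subbundles, and they stabilize to a subbundle $F\supset L$ that is flat along leaves. By induction on $j$, any class that has type $(1,0)$ throughout $U$ lies in $F$. This applies to $e+iJe$, so it is enough to show that $F=L$.

Suppose $\rank F\geq2$. Let $W$ be the total space of $F$ over $Z$, with its tautological pair of forms $\sigma=(\om,\eta)$. Leaves of $Z$ lift to $W$ inside fibers of $\Psi$. Thus Lemma \ref{lem:rank} applies, and
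\[
\rank d\Psi\leq2g+\rank F\leq3g .
\]
At a general point, $(\om,\eta)$ is a linearly independent isotropic pair, so its $G$-orbit has dimension $4g-1>3g$. This contradicts Lemma \ref{lem:rank}.
\end{proof}

Sections \ref{sec:charts}--\ref{sec:erg} use the hypotheses of Theorem \ref{thm:family} only through Lemma \ref{lem:nondeg}.

\section{Charts and flow boxes}\label{sec:charts}

This section describes the foliation near infinity. It is convenient to work on the complex manifold $Y=Z/2^\Z$, the quotient of $Z$ by scaling by $2$. Let $d=\dim_\C Y$, let $\wt Y$ be the universal cover, and let $\mathbb B\subset\C^d$ be the unit ball. We write $\lesssim$ and $\asymp$ for inequalities up to constants that do not depend on the point of $Y$ or on the small parameters. \\

\paragraph{\bf Bounded charts.} We first find charts in which the period map is uniformly bounded.

\begin{lem}\label{lem:charts}
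After shrinking $B$, there are a K\"ahler form $\kap$ on $B$, a complete Hermitian metric on $Y$ whose volume measure $m$ is finite, and holomorphic embeddings $\iota_p:\mathbb B\to\wt Y$ with $\iota_p(0)=p$ for $p\in\wt Y$, permuted by the deck group. The following hold uniformly in $p$.
\begin{enumerate}
\item In the chart $\iota_p$, the metric is comparable to the Euclidean metric. The coefficients of the metric and of $\kap$ are bounded, as are their derivatives of each order.
\item Choose a flat symplectic basis of $\V$ in which the Hodge structure at $p$ is standard, and scale so that $\Area(p)=1$. Then on the chart, the Hodge structure stays in a fixed compact subset of the Siegel space, $\Phi$ is bounded, and $\Area\asymp1$.
\end{enumerate}
\end{lem}

\begin{proof}
Shrink $B$ so that the abelian scheme has a level $3$ structure. Choose a smooth projective compactification $B_0$ with simple normal crossing boundary. Local monodromies are unipotent, so the de Rham bundle of the abelian scheme and its Hodge subbundle have canonical algebraic extensions \cite{Del,Sch}. After blowing up, $L$ extends to a subbundle as well.

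Near a point of $B_0$, let $s_j$ be algebraic equations for the boundary components, and put $y_j=-\log|s_j|$. Let $\om_0$ be an algebraic generator of the extension of $L$. By the nilpotent orbit theorem \cite{Sch}, there is a real symplectic basis whose normalized forms are a frame of the extended Hodge bundle, with period matrix
\[
\tau=\sum_j\frac{\log s_j}{2\pi i}N_j+(\text{holomorphic}),\qquad N_j\geq0,\qquad \im\tau\asymp I+\sum_jy_jN_j .
\]
If $v$ is the coordinate vector of $\om_0$ in this frame, then $\Area(\om_0)\asymp1+\sum_jy_j|N_jv|^2$. Along $s_j=0$, the vector $N_jv$ represents the image of $\om_0$ under the residue of $\nabla$, which is algebraic. Extend the components of this image, taken in an algebraic frame, to regular functions $q_{jl}$. Since $y_j|s_j|^2$ is bounded,
\begin{equation}\label{eq:norm}
\Area(\om_0)\asymp1+\sum_{j,l}y_j|q_{jl}|^2 .
\end{equation}
Cover $B_0$ by finitely many open sets on which \eqref{eq:norm} holds with $y_j\geq1$ and $|q_{jl}|\leq1/e$. Discard the $q_{jl}$ that vanish identically, and remove the zeros of the others from $B$.

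Now choose a projective simple normal crossing compactification $\ol B$ dominating $B_0$, and let $\kap$ be a K\"ahler form on $\ol B$. Choose very ample classes that span the N\'eron--Severi group over $\Q$, and add $\dim B+1$ general members of each to the boundary. At any boundary point, the components not passing through that point then still span. By the residue exact sequence, the meridians of the components through the point are independent in $H_1(B;\Q)$.

Let $g_P$ be a metric of Poincar\'e type on $B$. It is complete, has finite volume, and has bounded geometry in the usual quasi-coordinates, which are balls in the universal covers of punctured polydiscs \cite{Kob}. In these coordinates, $\kap$ and its derivatives are bounded. By the independence of meridians, the coordinate balls embed in the universal cover of $B$. We take them small enough that each lies over one of the chosen open subsets of $B_0$. By the Schwarz lemma, on such a ball the Hodge structure stays a bounded distance from its value at the center.

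Let $t_i$ be sections defining the boundary components of $\ol B$, with smooth norms $\|t_i\|\leq1/e$, and put
\[
\Lambda=1+\sum_i\log(-\log\|t_i\|).
\]
This function has bounded derivatives in quasi-coordinates and lies in every $L^q(g_P)$ with $q<\infty$. Moreover, $y_j\lesssim e^\Lambda$.

We claim that $\Area(\om_0)$ varies by a bounded factor on the ball of radius $c/\Lambda(x)$ about a center $x$, for a small constant $c$. The functions $y_j$ and $h=-\log|q_{jl}|$ are positive and harmonic on the full coordinate ball. By Harnack's inequality, on the smaller ball we have $y_j\asymp y_j(x)$ and $|h-h(x)|\leq h(x)/2\Lambda(x)$. If $h(x)\leq2\Lambda(x)$, then $|q_{jl}|\asymp|q_{jl}(x)|$. Otherwise $h\geq\Lambda(x)$, so $y_j|q_{jl}|^2\lesssim1$ throughout the ball. The claim follows from \eqref{eq:norm}.

Finally, give $Y$ the metric $\Lambda^2g_P+|\partial\log\Area|^2$. It is complete and has finite volume. Given $p$ over $x$, let $\widehat\om$ be the constant multiple of $\om_0$ passing through $p$. Define $\iota_p$ by rescaling the map $(w,\zeta)\mapsto e^\zeta\widehat\om(w)$, where $w$ ranges over a ball of radius comparable to $1/\Lambda(x)$ and $\zeta$ over a small disc. The claim gives (2), and (1) then follows from Cauchy's estimates after decreasing the radii.
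\end{proof}

We choose the charts to depend measurably on $p$. \\

\paragraph{\bf The Jacobian of the period map.} Give $V_\C$ the Hodge norm divided by $\Area^{1/2}$. For a small constant $c>0$, define
\[
r=c\,\big|\textstyle\bigwedge^{2g}d\Phi\big|:Y\to(0,1/4].
\]
In each chart, $r\asymp c|\Theta|$, where $\Theta$ is the vector of maximal minors of $d\Phi$. This vector is holomorphic and bounded near the center, and $|dr|\lesssim c(|\Theta|+|\partial\Theta|)$. Thus $r$ is Lipschitz with constant $O(c)$.

\begin{lem}\label{lem:jac}
We have $\displaystyle\int_Y\frac{|d\log r|}{\log(1/r)}\,dm<\infty$.
\end{lem}

\begin{proof}
In a chart, put $u=\log(C/|\Theta|^2)$, with $C$ chosen so that $u\geq1$ on $\frac12\mathbb B$. Then $u\asymp\log(1/r)$. For the Euclidean Laplacian, we have $\Delta u\leq0$ and $4|\partial\Theta|^2/|\Theta|^2=-\Delta u+|\nabla u|^2$. Hence
\[
\frac{4|\partial\Theta|^2}{|\Theta|^2u^2}\leq\frac{-\Delta u}{u}+\frac{|\nabla u|^2}{u^2}=-\Delta\log u .
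\]
Let $\chi$ be a fixed cutoff supported in $\frac12\mathbb B$ and equal to $1$ on $\frac14\mathbb B$. Since $|\nabla\log u|^2\leq-\Delta\log u$, integration by parts and Cauchy--Schwarz give
\[
\int\chi^2(-\Delta\log u)\leq4\int|\nabla\chi|^2 .
\]
So the integrand in the lemma has uniformly bounded integral over $\iota_p(\frac14\mathbb B)$. Now average over $p\in Y$ and use $m(Y)<\infty$.
\end{proof}

\paragraph{\bf Flow boxes.} In the chart at $p$, the singular values of $d\Phi_p$ are bounded above, so the least of the $2g$ nonzero ones is $\gtrsim r(p)/c$. On the ball of radius $10r(p)$, the derivative $d\Phi$ differs from $d\Phi_p$ by $O(r(p))$. Let $z$ be the orthogonal projection onto $\ker d\Phi_p$, and invert $d\Phi_p$ on the orthogonal complement. For $c$ small, the map
\[
w\mapsto\big(z(w),\,d\Phi_p^{-1}(\Phi(w)-\Phi(p))\big)
\]
is $C^1$-close to the identity on this ball. We now fix $c$.

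For $t\leq4$, let $\cB_p(t)$ be the set where both components have norm less than $t\,r(p)$. The coordinates $(z,\vp)$, with $\vp=\Phi$, identify $\cB_p(t)$ with the product of a ball and an ellipsoid. The plaques of the foliation are the sets $\{\vp=\text{const}\}$. We have $r\asymp r(p)$ on $\cB_p(4)$. The ellipsoid for $t=1$ contains a ball of radius $\gtrsim r(p)^2$, and
\begin{equation}\label{eq:vol}
\int_{\cB_p(4)}dz\,d\vp\asymp r(p)^{2d+2}.
\end{equation}

Put $\ell=c'r^2$, where $c'>0$ is a much smaller constant. The inverse coordinate map $w(z,\vp)$ is holomorphic, with $|w|\lesssim r(p)$ and $|\partial w/\partial z|\lesssim1$. Cauchy's estimates on $\cB_p(3)$ give
\begin{equation}\label{eq:cauchy}
|\partial_\vp^jw|\lesssim r(p)\,\ell(p)^{-j},\qquad|\partial_\vp^j\partial_zw|\lesssim\ell(p)^{-j}.
\end{equation}

We call a smooth function $\psi\geq0$ \emph{adapted to $p$} if it is supported in $\cB_p(1)$ and its derivatives of order $j\leq2$ in the chart are $O(r(p)^{-2d-j})$. There is an equivariant family of uniformly adapted functions $\psi_p$ with $\int_{\wt Y}\psi_p(x)\,dm(p)=1$ for all $x$. To obtain it, take a standard bump of radius $r(p)/2$ and height $r(p)^{-2d}$ in each chart, and divide by its integral over $p$. Since $r$ varies slowly, this integral is $\asymp1$ and has derivatives of size $O(r^{-j})$. Unfolding shows that for any finite signed measure $\nu$ on $Y$,
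\begin{equation}\label{eq:unfold}
\nu(Y)=\int_Y\Big(\int_{\wt Y}\psi_p\,d\nu\Big)\,dm(p).
\end{equation}

\section{An inequality on the Heisenberg group}\label{sec:heis}

Here we construct the bounded subharmonic quantity described in the introduction, and we explain how to use it when the Hodge structure varies from point to point. \\

\paragraph{\bf The Heisenberg group.} Let $E$ be a symplectic vector space of dimension $2g-2$. Let $N=E\times\R$, with product
\[
(u,s)(v,t)=(u+v,\,s+t-\lr{u,v}).
\]
For $u\in E$, let $X_u$ be the corresponding left-invariant vector field, and let $T=\partial_s$. Then $[X_u,X_v]=-2\lr{u,v}T$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of real $L^2$ functions on $N$.

For $\lambda\in L^1(N)$, define
\[
P_\lambda h(y)=\int h(yn)\lambda(n)\,dn,\qquad\lambda^\del(u,s)=\del^{-2g}\lambda(u/\del,s/\del^2).
\]
If $\lambda\in C_c^\infty(N)$, then $P_\lambda X_u=-P_{X_u\lambda}$. In particular, $P_\lambda$ composed with any left-invariant differential operator is bounded on $L^2$.

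Suppose $\nu\in C_c^\infty(N)$ has integral $0$. Then $\nu$ is the Euclidean divergence of a compactly supported vector field. We have $\partial_v=X_v+\lr{u,v}T$ at $(u,s)$, and $T$ is a multiple of a commutator. So for any basis $e_i$ of $E$, there are $\lambda_i\in C_c^\infty(N)$ with
\begin{equation}\label{eq:div}
P_\nu=\sum_iP_{\lambda_i}X_{e_i}.
\end{equation}

\paragraph{\bf Resolvents.} Let $J$ be a point of the Siegel space of $E$, and put $|(u,s)|=(|u|^4+s^2)^{1/4}$, using the Hodge norm of $J$. For an orthonormal basis $e_i$, write $\nabla h=(X_{e_i}h)_i$ and $\dv U=\sum_iX_{e_i}U_i$. Define
\[
\cL_J=1-\dv\nabla-8g^2T^2,\qquad R_J=\cL_J^{-1}=P_{k_J}.
\]
The kernel $k_J$ has integral $1$, and it is \emph{symmetric}, meaning $k_J(n^{-1})=k_J(n)$.

The operator $1-\cL_J$ is the Laplacian of a left-invariant Riemannian metric. Hence, by standard estimates \cite{VSC}, the left-invariant derivatives of $k_J$ of order $j$ decay exponentially at infinity and are $O(\varrho^{3-2g-j})$ at small Riemannian distance $\varrho$ from the identity. The family $k_J$ is equivariant under $\Sp(E)$. Thus differentiating in $J$ amounts to applying linear vector fields, which vanish at the identity. It follows that for $J$ in a compact set, $k_J$ and its $J$-derivatives of order at most $4$ are dominated by a single function $\fm$ with
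\[
\int(1+|n|)^j\,\fm(n)\,dn<\infty\qquad\text{for all }j .
\]

A tangent vector to the Siegel space at $J$ is a symmetric endomorphism $S$ of $E$ with $SJ=-JS$. Along the corresponding geodesic, $\dv\nabla$ becomes $\dv e^{tS}\nabla$. The complex structure on the tangent space is $S\mapsto\pm JS$. Let $K_{J,S}$ be the sum of the second derivatives of $k_J$ along the geodesics in the directions $S$ and $JS$. Since the Siegel space is K\"ahler, this is the Levi form of $J\mapsto k_J$. Consequently, if $J$ depends holomorphically on a point of a K\"ahler manifold, then
\begin{equation}\label{eq:levi}
\Delta k_J=\sum_iK_{J,S_i},
\end{equation}
where the $S_i$ are the images of a unitary frame. Each $K_{J,S}$ is symmetric and has integral $0$. For any kernel $K$, put $Q_K(h)=-(P_Kh,h)$.

\begin{lem}\label{lem:pos}
Let $K=K_{J,S}$ and $h\in L^2(N)$. Then $Q_K(h)\geq0$. Moreover, for $\lambda\in C_c^\infty(N)$ and $v\in E$,
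\[
\|P_\lambda X_{Sv}h\|^2\leq C|v|^2\,Q_K(h),
\]
where $C$ depends only on $\lambda$ and on a compact set containing $J$.
\end{lem}

\begin{proof}
Write $R=R_J$ and $\cL=\cL_J$, and put
\[
w=Rh,\qquad U=S\nabla w,\qquad w_1=R\dv U,\qquad w_2=R\dv JU .
\]
Along a geodesic, $R''=-R\cL''R+2R\cL'R\cL'R$. In the direction $S$, we have $\cL'w=-\dv U$ and $(\cL''w,w)=\|U\|^2$. In the direction $JS$, the same holds with $JU$ in place of $U$. Therefore
\[
Q_K(h)=2\|U\|^2-2\Xi,\qquad\Xi=(\cL w_1,w_1)+(\cL w_2,w_2).
\]
Let $W=J\nabla w_2-\nabla w_1$. Integrating by parts gives
\[
\Xi=(w_1,\dv U)+(w_2,\dv JU)=(W,U),
\]
and hence
\[
Q_K(h)=2\|U-W\|^2+2\big(\Xi-\|W\|^2\big).
\]
The commutation relations give $(\nabla w_1,J\nabla w_2)=\pm(2g-2)(w_1,Tw_2)$. So
\[
\|W\|^2\leq\|\nabla w_1\|^2+\|\nabla w_2\|^2+\tfrac12\|w_1\|^2+8g^2\|Tw_2\|^2 .
\]
The term $-8g^2T^2$ was included in $\cL$ to absorb the last summand. We conclude that
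\begin{equation}\label{eq:gain}
Q_K(h)\geq2\|U-W\|^2+\|w_1\|^2+\|w_2\|^2 .
\end{equation}

For the second statement, we use $[X_u,\cL]=4TX_{Ju}$ and $JS=-SJ$ to write
\[
X_{Sv}h=\cL X_{Sv}w-4TX_{SJv}w .
\]
The functions $X_{Sv}w$ and $X_{SJv}w$ are the components of $U=(U-W)+J\nabla w_2-\nabla w_1$ along $v$ and $Jv$. Thus $X_{Sv}h$ is a sum of left-invariant differential operators, with coefficients $O(|v|)$, applied to $U-W$, $w_1$ and $w_2$. Now apply $P_\lambda$ and use \eqref{eq:gain}.
\end{proof}

By dilation, $Q_{K^\del}\geq0$ and $\|P_{\lambda^\del}\,\del X_{Sv}h\|^2\leq C|v|^2Q_{K^\del}(h)$ for all $\del>0$. \\

\paragraph{\bf Variable coefficients.} Identify $N$ with the Euclidean space $\R^{2g-1}$. Fix an even smooth function $\theta$, supported in the unit ball, with $\int\theta^2=1$. Given $0<\del\leq\ell\leq1$, put $\rho=\sqrt{\del\ell}$. For a measurable function $h:N\to[0,1]$, define
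\[
\theta_y(y')=\rho^{-(2g-1)/2}\,\theta\Big(\frac{y'-y}{\rho}\Big),\qquad\ol h(y)=\int\theta_y^2h,\qquad h_y=\theta_y\cdot\big(h-\ol h(y)\big).
\]
With $\wt\fm=(1+|n|)^4\fm$, we measure the local oscillation of $h$ by
\[
e_\del(y)=\int|h(yn)-h(y)|^2\,\wt\fm^\del(n)\,dn+\rho^{1-2g}\int_{|y'-y|<\rho}|h(y')-\ol h(y)|^2\,dy' .
\]
The function $e_\del$ is uniformly bounded. For fixed $h$ and $\ell$, it tends to $0$ in $L^1_{\rm loc}$ as $\del\to0$.

\begin{lem}\label{lem:loc}
Let $y\mapsto K_y$ be a family of symmetric kernels of integral $0$, vanishing for $y$ outside a subset $O$ of a fixed bounded set. Suppose that $|\partial_y^jK_y|\leq M\ell^{-j}\fm$ for $j\leq2$. Then
\[
\Big|\iint|h(yn)-h(y)|^2K_y^\del(n)\,dn\,dy-2\int Q_{K_y^\del}(h_y)\,dy\Big|\lesssim M\,\frac\del\ell\int_{O^+}e_\del ,
\]
where $O^+$ is the $\ell$-neighborhood of $O$.
\end{lem}

\begin{proof}
By the symmetry of $K_y$,
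\[
2Q_{K_y^\del}(h_y)=\iint\theta_y(y')\theta_y(y'n)\,|h(y'n)-h(y')|^2K_y^\del(n)\,dn\,dy'-2\int\theta_y\,(h-\ol h(y))^2\,P_{K_y^\del}\theta_y .
\]
Write $y'n=y'+v$ in Euclidean coordinates. Then $y'n^{-1}=y'-v$. If $n$ is the dilate by $\del$ of $n_0$, then $|v|\lesssim\del(1+|n_0|)^2$. Since $K_y$ is symmetric with integral $0$, only second differences of $\theta_y$ contribute to $P_{K_y^\del}\theta_y$. Hence on the support of $\theta_y$,
\[
|P_{K_y^\del}\theta_y|\lesssim M\rho^{-(2g-1)/2}\,\del^2/\rho^2 .
\]
As $\del^2/\rho^2=\del/\ell$, the last term above is $O(M(\del/\ell)e_\del(y))$.

Now integrate the first term over $y$, with $y'$ and $n$ fixed. The measure $\theta_y(y')\theta_y(y'+v)\,dy$ has bounded total variation and total mass $1+O(|v|^2/\rho^2)$. It is supported within $\rho$ of $y'$, and it is symmetric about $y'+v/2$ because $\theta$ is even. Expanding $K_y$ to second order about $y'$ gives
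\[
\Big|\int K_y^\del(n)\,\theta_y(y')\theta_y(y'n)\,dy-K_{y'}^\del(n)\Big|\lesssim M\Big(\frac{|v|^2}{\rho^2}+\frac{|v|}{\ell}+\frac{\rho^2}{\ell^2}\Big)\fm^\del(n)\lesssim M\,\frac\del\ell\,\wt\fm^\del(n).
\]
The left side vanishes unless $y'\in O^+$. The lemma follows.
\end{proof}

We will also need to remove the cutoffs $\theta_y$. Let $\nu\in C_c^\infty(N)$ have integral $0$. Then $P_{\nu^\del}$ kills constants, and for $n$ in the support of $\nu^\del$ we have $|\theta_y(y'n)-\theta_y(y')|\lesssim\rho^{-(2g-1)/2}\del/\rho$. Therefore $\|P_{\nu^\del}h_y-\theta_yP_{\nu^\del}h\|^2$ is bounded by a constant times $\del/\ell$ times the mean of $|h-\ol h(y)|^2$ over a ball of radius $O(\rho)$ about $y$. For fixed $h$ and $\ell$, and a bounded set $O$, this gives
\begin{equation}\label{eq:comm}
\int_O\|P_{\nu^\del}h_y-\theta_yP_{\nu^\del}h\|^2\,dy=o(\del).
\end{equation}

\section{Ergodicity}\label{sec:erg}

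We now prove Theorem \ref{thm:family} and deduce the other results. Shrink $B$ so that Lemmas \ref{lem:nondeg} and \ref{lem:charts} hold. Extend the indicator function of a measurable union of leaves in $Z_1$ to a function
\[
f:Y\to\{0,1\}
\]
that is invariant under positive scalars. It is constant on leaves, so in each flow box it is a function of $\vp$ alone. We must show that $f$ is constant almost everywhere. \\

\paragraph{\bf Transverse displacements.} Let $x\in Y$ have period $\vp=a+ib$ and area $\al$. Let $N_x$ be the Heisenberg group of $E_\vp$, with the Hodge structure at $x$. For $n=(u,s)\in N_x$, put
\[
\vp\cdot n=(a+\sqrt\al\,u+sb)+ib .
\]
This preserves $b$ and $\al$. We call a level set of $(b,\al)$ in $V_\C$ a \emph{slice}. On a slice, all the spaces $E_\vp$ are identified with $b^\perp/\R b$, and hence with each other.

Choose a base point $a_0+ib$ in a slice, and parametrize the slice by $y\mapsto(a_0+ib)\cdot y$. If $y=(u,s)$, then a vector $v\perp\{a_0,b\}$ is represented at $y$ by $v+\al^{-1/2}\lr{v,u}b$. It follows that the displacement $\vp\mapsto\vp\cdot n$ becomes right multiplication $y\mapsto yn$. The measure $d\vp/\al^{2g}$ is invariant under the holonomy of the foliation, and it disintegrates into Haar measures on slices.

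For $|n|\leq\ell(x)$, define
\[
D(x,n)=|f(\vp\cdot n)-f(\vp)|^2,
\]
where $f$ is evaluated in the box $\cB_x(4)$. The same formula holds in $\cB_p(4)$ whenever $x\in\cB_p(1)$. Indeed, the segment from $\vp$ to $\vp\cdot n$ lifts to a path starting at $x$ of length $O(c'r(x))$, and this path stays in both boxes. In particular, $D$ is locally constant as $x$ moves along a leaf and $n$ is transported flatly. \\

\paragraph{\bf Integrating by parts along leaves.} Leaves are immersed in $B$, so $\kap$ is a K\"ahler form on each leaf. From now on, $\nabla$, $\dv$ and $\Delta$ refer to this leafwise metric, with $n$ transported flatly. Let $\mu$ be the product of the leafwise volume with $d\vp/\al^{2g}$. Since $\kap$ is bounded in the Hermitian metric of $Y$, the coarea formula gives
\begin{equation}\label{eq:coarea}
|\Delta u|\,d\mu\lesssim|dd^cu|\,r^2\,dm,\qquad|\nabla u\cdot\nabla v|\,d\mu\lesssim|du|\,|dv|\,r^2\,dm .
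\end{equation}
The forms on the right are taken along leaves and are measured in the Hermitian metric.

Let $k(x,n)$ be the resolvent kernel of Section \ref{sec:heis} on $N_x$, and let $\del=2^{-i}$. Use a smooth dyadic partition of unity in $|n|/\del$ to write
\[
k^\del=\sum_{j\geq0}k_j^\del ,
\]
where $k_j^\del$ is supported in $|n|\leq2^j\del$, and also in $|n|\geq2^{j-2}\del$ if $j\geq1$. The Hodge structure has bounded derivative by Lemma \ref{lem:charts}. So the decay of $\fm$ gives
\begin{equation}\label{eq:tail}
\int\big(|dk_j^\del|+|dd^ck_j^\del|\big)\,dn\lesssim4^{-j}.
\end{equation}
Fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\chi_j=\chi(\ell/2^j\del)$, so that $D$ is defined on the support of $\chi_jk_j^\del$. Define
\[
H_\del(x)=\sum_j\chi_j(x)\int_{N_x}D(x,n)\,\Delta k_j^\del(x,n)\,dn .
\]
By \eqref{eq:coarea} and \eqref{eq:tail}, we have $|H_\del|\,d\mu\lesssim\ell\,dm$.

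We call a sequence $\eps_i\geq0$ \emph{negligible} if $\eps_i\leq\gamma_i+o(1)$ for some $\gamma_i\geq0$ with $\sum\gamma_i/i<\infty$. A negligible sequence has $\liminf\eps_i=0$. Negligible sequences are preserved by finite sums and by convolution with exponentially decaying sequences.

\begin{lem}\label{lem:stokes}
The sequence $2^i\big|\int_YH_{2^{-i}}\,d\mu\big|$ is negligible.
\end{lem}

\begin{proof}
Since $D$ is locally constant along leaves and the transverse measure is invariant,
\[
\int_Y\int_{N_x}D\,\dv\big(\chi_j\nabla k_j^\del\big)\,dn\,d\mu=0 .
\]
To justify this on the noncompact space $Y$, insert compactly supported cutoffs whose differentials tend to $0$ uniformly. These exist because the metric is complete. The resulting errors tend to $0$ by \eqref{eq:coarea}, \eqref{eq:tail} and $m(Y)<\infty$.

Expanding the divergence and summing over $j$, we get
\[
\Big|\int_YH_\del\,d\mu\Big|\lesssim\sum_j4^{-j}\int_Y|d\chi_j|\,\ell\,dm\lesssim\del\sum_j2^{-j}\gamma_{i-j},
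\]
where
\[
\gamma_i=\int_{\{2^{-i}\leq\ell\leq2^{1-i}\}}|d\log\ell|\,dm .
\]
We have $\gamma_i=0$ for $i\leq0$, and $\sum_{i\geq1}\gamma_i/i<\infty$ by Lemma \ref{lem:jac}.
\end{proof}

\paragraph{\bf Positivity in a flow box.} Let $\psi$ be adapted to $p$. In the box at $p$, define kernels $K_{z,\vp}$ by
\[
K_{z,\vp}\,dz\,d\vp=\psi\,\Delta k\,d\mu .
\]
By \eqref{eq:levi}, each $K_{z,\vp}$ is a nonnegative combination of kernels $K_{J,S}$. Suppose $\del\leq\ell(p)$. On the slice through $\vp$, let $h$ be the restriction of $f$, extended by $0$ outside the box. Let $f_\vp$ be the localized function $h_y$ of Section \ref{sec:heis}, with $y=\vp$ and $\ell=\ell(p)$. Note that $f_\vp$ does not depend on $z$. Define
\[
G(\psi,\del)=2\iint Q_{K^\del_{z,\vp}}(f_\vp)\,dz\,d\vp .
\]
For $\del>\ell(p)$, put $G(\psi,\del)=0$. By Lemma \ref{lem:pos}, we always have $G(\psi,\del)\geq0$.

\begin{lem}\label{lem:box}
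The difference $\int\psi H_\del\,d\mu-G(\psi,\del)$ is $O(\del)$, uniformly in $p$. For fixed $p$ and $\psi$, it is $o(\del)$ as $\del\to0$.
\end{lem}

\begin{proof}
Write $r=r(p)$ and $\ell=\ell(p)$. If $\del>\ell$, then $|\int\psi H_\del\,d\mu|\lesssim\ell<\del$. So suppose $\del\leq\ell$.

On the support of $\psi$, we have $\chi_j=1$ unless $2^j\del\gtrsim\ell$. By \eqref{eq:tail}, the remaining values of $j$ contribute $O((\del/\ell)^2\ell)$, with or without the factors $\chi_j$. Hence
\[
\int\psi H_\del\,d\mu=\iiint|h(\vp\cdot n)-h(\vp)|^2K^\del_{z,\vp}(n)\,dn\,dz\,d\vp+O(\del^2/\ell).
\]

We next check the hypotheses of Lemma \ref{lem:loc}. The kernel $\Delta k\,d\mu$ is a constant multiple of $dd^ck\wedge\kap^{d-2g-1}$ along the plaque, times $d\vp/\al^{2g}$. It is therefore a combination of $J$-derivatives of $k_J$ of order at most $2$. The coefficients are smooth functions of $w$, $\partial_zw$ and $\vp$, with bounded derivatives by Lemma \ref{lem:charts}. For the same reason, the slices are identified with a fixed group $N$ by uniformly bounded affine maps, and $J$ stays in a fixed compact set. By \eqref{eq:cauchy}, the derivatives of $K_{z,\vp}$ of order $j\leq2$ along slices are $O(r^{-2d}\ell^{-j}\fm)$.

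Apply Lemma \ref{lem:loc} with $M\asymp r^{-2d}$, for each $z$ and each slice, and integrate. The total error is
\[
O\Big(r^{-2d}\,\frac\del\ell\int_{\cB_p(2)}e_\del\,dz\,d\vp\Big).
\]
By \eqref{eq:vol} and $\ell\asymp r^2$, this is at most a constant times $\del$ times the mean of $e_\del$ over the box. That mean is uniformly bounded, and it tends to $0$ for fixed $p$.
\end{proof}

\paragraph{\bf Oscillation of an invariant function.} Fix $x_0\in Y$. Near $\Phi(x_0)$, choose base points in the slices and symplectic identifications of their groups with a fixed $N$, depending smoothly on the slice. The operators $P_\lambda$ and the vector fields $X_u$ then act slice by slice. In what follows, constants may depend on $x_0$.

\begin{lem}\label{lem:osc}
There is a neighborhood $U$ of $\Phi(x_0)$ such that for every $\nu\in C_c^\infty(N)$ with integral $0$, the sequence
\[
\frac1\del\int_U|P_{\nu^\del}f|^2\,d\vp,\qquad\del=2^{-i},
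\]
is negligible.
\end{lem}

\begin{proof}
Choose a small bump function $\psi_0\leq1$ in the box at $x_0$, whose support embeds in $Y$. Choose it to equal $1$ on a product $U_0\times U'$, where $U_0$ is a ball in the $z$-coordinate and $U'$ is a neighborhood of $\Phi(x_0)$. The functions $(1-\psi_0)\psi_p$ are uniformly adapted. By \eqref{eq:unfold},
\[
\int_YH_\del\,d\mu=\int\psi_0H_\del\,d\mu+\int_Y\Big(\int(1-\psi_0)\psi_pH_\del\,d\mu\Big)\,dm(p).
\]
Apply Lemma \ref{lem:box} to each term. Since $m(Y)<\infty$, dominated convergence shows that the errors add up to $o(\del)$. All of the terms $G$ are nonnegative. So by Lemma \ref{lem:stokes}, the sequence $G(\psi_0,\del)/\del$ is negligible.

Fix $\vp\in\ol{U'}$, and let $S_l(z)$ be the derivatives of the Hodge structure along a unitary frame of the plaque. We claim that the images of the $S_l(z)$, for $z\in U_0$, span $E$. The image of a tangent vector $S$ is $J$-invariant and $S$ is symmetric, so the symplectic complement of this image is $\ker S$. Thus a vector $e$ that is symplectically orthogonal to all of the images is killed by every derivative of $J$. Then $Je$ is constant on $U_0$, and $e=0$ by Lemma \ref{lem:nondeg}. This proves the claim.

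Take adjoints with respect to a fixed inner product on $E$. By the claim, the operator $\Gamma=\int_{U_0}\sum_lS_lS_l^\ast\,dz$ is invertible, uniformly for $\vp\in\ol{U'}$. So every $u\in E$ can be written as
\[
u=\int_{U_0}\sum_lS_l(z)v_l(z)\,dz,\qquad v_l=S_l^\ast\Gamma^{-1}u,\qquad|v_l|\lesssim|u| .
\]
Since $f_\vp$ does not depend on $z$, it follows from \eqref{eq:div}, Lemma \ref{lem:pos} and Cauchy--Schwarz that
\[
\|P_{\nu^\del}f_\vp\|^2\lesssim\int_{U_0}Q_{K^\del_{z,\vp}}(f_\vp)\,dz .
\]
Integrate this over $\vp\in U'$, and let $U$ be a neighborhood of $\Phi(x_0)$ with closure in $U'$. We have $\int\theta_y(y')^2\,dy=1$ for every $y'$. Together with \eqref{eq:comm} and dominated convergence over the slices, this gives
\[
\int_U|P_{\nu^\del}f|^2\,d\vp\lesssim G(\psi_0,\del)+o(\del). \qedhere
\]
\end{proof}

\begin{lem}\label{lem:horiz}
For every $u\in E$, we have $X_uf=0$ as a distribution near $\Phi(x_0)$.
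\end{lem}

\begin{proof}
Fix $\lambda\in C_c^\infty(N)$ with integral $1$, and let $\nu$ be the difference between the dilate of $\lambda$ by $1/2$ and $\lambda$ itself. In $L^2(U)$,
\[
f=P_{\lambda^\del}f+\sum_{j\geq0}P_{\nu^{2^{-j}\del}}f .
\]
Let $\tau_\del$ denote displacement by $(\del u,0)$, which is the time-$\del$ flow of $X_u$. Then
\[
(P_{\lambda^\del}f)\circ\tau_\del-P_{\lambda^\del}f=P_{\nu_1^\del}f ,
\]
where $\nu_1$ is the difference between a left translate of $\lambda$ and $\lambda$. Both $\nu$ and $\nu_1$ have integral $0$. So by Lemma \ref{lem:osc}, on a smaller neighborhood $U_1$ there is a negligible sequence $\eps_i$ such that for $\del=2^{-i}$,
\[
\int_{U_1}|f\circ\tau_\del-f|^2\lesssim\Big(\sum_{j\geq0}\big(2^{-j}\del\,\eps_{i+j}\big)^{1/2}\Big)^2\lesssim\del\sum_{j\geq0}2^{-j/2}\eps_{i+j}.
\]
The last sum is again negligible, so it tends to $0$ along a subsequence. Since $f$ takes only the values $0$ and $1$, we have $|f\circ\tau_\del-f|^2=|f\circ\tau_\del-f|$. Thus the difference quotients $(f\circ\tau_\del-f)/\del$ tend to $0$ in $L^1(U_1)$ along a subsequence. They converge to $X_uf$ as distributions, so $X_uf=0$.
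\end{proof}

\paragraph{\bf Proofs of the main results.} We can now conclude.

\begin{proof} (of Theorem \ref{thm:family})
Near any point of $Y$, regard $f$ as a function of $(a,b)\in V\times V$. By Lemma \ref{lem:horiz}, $f$ is annihilated by every smooth vector field with values in $E_\vp\times0$. Multiplication by $i$ permutes the leaves. Applying Lemma \ref{lem:horiz} to $\om\mapsto f(i\om)$, we get the same statement for $0\times E_\vp$.

The smooth vector fields that annihilate a distribution are closed under brackets. Since $E_\vp\neq0$, the Heisenberg relations give the fields $(b,0)$ and $(0,a)$, and their bracket gives $(a,-b)$. Finally, $f$ is annihilated by the scaling field $(a,b)$. These directions span $V\times V$. So $f$ is almost everywhere equal to a constant near each point of $Y$. Since $Y$ is connected, $f$ is almost everywhere constant.
\end{proof}

\begin{proof} (of Theorem \ref{thm:main} and Corollary \ref{cor:bundle})
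Add a level structure, and let $B$ be the smooth locus of a component of the projectivization of $Z$. This gives a family with $\V=H^1$.

If $Z$ lies over a single point of $\cA_g$, then $\dim Z\leq g$ and the leaves are points. Otherwise the monodromy group is infinite. Since $Z$ is Hodge generic, Andr\'e's theorem shows that this group is Zariski dense. A point of $Z$ is locally determined by its Hodge structure and its period. So the Hodge structure is nonconstant along any leaf of positive dimension.

If $\dim Z\geq2g+1$, then the leaves have positive dimension, and Theorem \ref{thm:family} applies. Conversely, if the leaves have positive dimension, then $\Phi$ is generically a submersion by Lemma \ref{lem:nondeg}, so $\dim Z\geq2g+1$. A foliation of $Z_1$ by points is not ergodic. This proves Theorem \ref{thm:main}.

Corollary \ref{cor:bundle} is the case where $Z$ is the full Hodge bundle over $S$, which has dimension $\dim S+g$.
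\end{proof}

\begin{proof} (of Corollaries \ref{cor:strata} and \ref{cor:orbit})
Let $\cM$ be an orbit closure, and let $\V$ be the projection of its real tangent bundle to absolute cohomology. By Filip \cite{Fil1,Fil2}, $\cM$ is algebraic and $\V$ is a summand of the variation of Hodge structure on $H^1$. By Eskin--Filip--Wright \cite{EFW}, the monodromy of $\V$ is Zariski dense in its symplectic group.

In particular, every stratum component $\cC$ is Hodge generic. Since $\dim\cC=2g+n-1$, a subvariety $Z$ as in Corollary \ref{cor:strata} has dimension at least $2g+1$. Its map to $\Om\cA_g$ has finite fibers, so the proof of Theorem \ref{thm:main} applies to $Z$.

Now suppose that $\cM$ has rank at least $2$ and field of definition $\Q$. If the Hodge structure of $\V$ is nonconstant along some leaf, then the foliation of $\cM_1$ is ergodic by Theorem \ref{thm:family}. Suppose instead that it is constant along all leaves. Since $\V$ is rational, it defines an algebraic map from $\cM$ to the Hodge bundle over a moduli space of polarized abelian varieties. This map is constant on leaves, and the periods are locally constant on its fibers. So the leaves are components of its fibers, and hence are closed and algebraic.
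\end{proof}

\end{document}
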